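\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand\C{\mathbb{C}}
\newcommand\Cs{\mathbb{C}^*}
\newcommand\D{\mathbb{D}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathbb{K}}
\newcommand\OO{\mathcal{O}}
\newcommand\id{\operatorname{id}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title{Commuting maps of the plane and the punctured plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ritt showed in 1923 that commuting polynomials have a common iterate, apart from some explicit exceptions. We prove the corresponding theorem for transcendental maps, with no assumption on their growth or their singular values.

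Two commuting transcendental self-maps of $\Cs$ always have a common iterate. Two commuting transcendental entire functions either have a common iterate, or have iterates of the form $p\circ q$ and $p\circ(q+1)$, where $q\circ p$ commutes with $z\mapsto z+1$. Thus every exception arises from two lifts of one self-map of the punctured plane.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $S$ denotes the plane $\C$ or the punctured plane $\Cs$. A holomorphic map $f:S\to S$ is \emph{transcendental} if it has an essential singularity at each point of $\widehat\C\setminus S$. We set $E=\id$ if $S=\C$, and $E=\exp$ if $S=\Cs$. A \emph{lift} of a self-map $f$ of $S$ is an entire function $\tilde f$ such that $E\circ\tilde f=f\circ E$.

Evdoridou, Mart\'i-Pete and Sixsmith \cite{EMS} used lifts to compare spiders' webs in $\C$ and in $\Cs$. They pointed out that Julia sets correspond under the exponential map, by a theorem of Bergweiler, but that escaping sets need not. This is connected with the fact that lifts are not unique. For example,
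\begin{equation}\label{eq:example}
z\mapsto z+e^z-1\quad\text{and}\quad z\mapsto z+e^z-1+2\pi i
\end{equation}
are lifts of the same map, and the origin is fixed by the first and escapes under the second. These two functions commute, but they have no common iterate.

Commuting maps were first studied by Julia \cite{Julia}, Fatou \cite{Fatou} and Ritt \cite{Ritt}. Ritt's theorem says that commuting non-linear polynomials have a common iterate, unless they come from power maps or Chebyshev polynomials. The transcendental problem goes back to Baker \cite{Baker58,Baker62}.

\begin{question}\label{q1}
Which pairs of transcendental maps commute? In particular, which commuting pairs have no common iterate?
\end{question}

Baker found all the entire functions that commute with $ae^{bz}+c$. Ng \cite{Ng} showed that if $f$ satisfies certain conditions on its factorisations and critical points, then every non-linear entire function that commutes with $f$ has the form $af^n+b$. The published classifications known to us all place restrictions of some kind on the maps; see the survey \cite{Kumar}. For results on the Julia sets of commuting functions, see \cite{BH,BRS}.

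Our main results answer Question~\ref{q1}, up to passing to iterates. They show that the mechanism behind \eqref{eq:example} is the only one.

\begin{theorem}\label{thm:entire}
Suppose that $f$ and $g$ are commuting transcendental entire functions. Then there exist $m,n\in\N$ such that one of the following holds.
\begin{enumerate}[(a)]
\item $f^m=g^n$.
\item There are entire functions $p,q$ such that $q\circ p$ commutes with $T(z)=z+1$, and
\[
f^m=p\circ q,\qquad g^n=p\circ T\circ q.
\]
\end{enumerate}
\end{theorem}

Conversely, any two functions of the form displayed in (b) commute. In the punctured plane there are no exceptions.

\begin{theorem}\label{thm:cstar}
Any two commuting transcendental self-maps of $\Cs$ have a common iterate.
\end{theorem}

In particular, such maps have the same Julia set and the same escaping set. For example, if a transcendental self-map of $\Cs$ commutes with one of the maps in \cite[Theorem~1.5]{EMS}, then its escaping set is a $\Cs$-spider's web.

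The proofs depend on three further results. The first allows us to divide one commuting map by another.

\begin{theorem}\label{thm:division}
Suppose that $g$ is a transcendental self-map of $S$. Then there exists $N\in\N$ with the following property. If a holomorphic map $d:S\to S$ commutes with $g$, and $M(r,\tilde d)\geq M^N(r,\tilde g)$ for all large $r$, then $d=d_1\circ g$ for some holomorphic map $d_1:S\to S$.
\end{theorem}

This leads to a Euclidean algorithm for commuting maps. There is no degree to make the algorithm stop, and if it did not stop we would obtain a flow of the following kind.

\begin{theorem}\label{thm:flow}
Let $\alpha$ be irrational, and set $\Gamma=(\Z+\alpha\Z)\cap[0,\infty)$. Suppose that $(\phi_s)_{s\in\Gamma}$ are non-constant holomorphic self-maps of $S$ such that $\phi_{s+t}=\phi_s\circ\phi_t$. Then every $\phi_s$ has an affine lift.
\end{theorem}

Semigroups of this kind, defined on proper subsets of the plane, occur in the renormalisation theory of Dudko and Lyubich \cite{DL}. Roughly speaking, we show that such a flow always blows up in finite time.

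Theorem~\ref{thm:division} follows from a result on the equation $h\circ u=h\circ v$. We say that a holomorphic function $u$ on the unit disc $\D$ has \emph{infinite order} if $(1-|z|)^p\log|u(z)|$ is unbounded above for every $p>0$.

\begin{definition}[Fibre system]
A \emph{fibre system} is a finite set of distinct holomorphic functions $u_j$ on $\D$, at least one of infinite order, such that $h\circ u_j$ is independent of $j$ for some non-constant entire function $h$.

We say that functions $u_j$ are \emph{standard of degree at most $D$} if there is a linear combination $t$ of them such that either
\begin{enumerate}[(A)]
\item $u_j=k(t+b_j)$, where $b_j\in\C$ and $k$ is a polynomial of degree at most $D$; or
\item $u_j=k(\omega_jt)$, where $\omega_j\in\Cs$ and $k(t)=t+k_0+k_1t^{-1}+\dots+k_Dt^{-D}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:rigid}
Suppose that a sequence of fibre systems is given, whose sizes tend to infinity. Then there exists $D$ such that, for each $K\in\N$, one of the systems contains at least $K$ functions that are standard of degree at most $D$.
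\end{theorem}

The equation $h\circ u=h\circ v$ with $u,v$ polynomials was studied by A. and C. R\'enyi \cite{Renyi} and by Baker and Gross \cite{BG}. Our proof borrows from Wiman--Valiron theory, from the subharmonic limits of Eremenko and Sodin \cite{ES}, and from the determinant method of Bombieri and Pila \cite{BP}. Error terms are handled with a version of Robinson's asymptotic numbers \cite{Robinson}.

\medskip\noindent
\textbf{Structure.} We prove Theorem~\ref{thm:rigid} in Section~\ref{S:rigid}, and deduce Theorem~\ref{thm:division} in Section~\ref{S:division}. Section~\ref{S:flow}, which can be read independently, contains the proof of Theorem~\ref{thm:flow}. The main results are proved in Section~\ref{S:main}.

\medskip\noindent
\textbf{Notation.} We write $M(r,f)=\max_{|z|=r}|f(z)|$, and $M^n(r,f)$ for its iterates in $r$. The letters $c,C$ denote positive constants, which may change from line to line. Bohr's covering theorem \cite[Theorem~6.9]{Hayman} gives an absolute constant $c_0>0$ such that, for entire functions $H$ and $\psi$,
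\begin{equation}\label{eq:bohr}
M(r,H\circ\psi)\geq M\big(c_0M(r/2,\psi-\psi(0))-|\psi(0)|,\,H\big),
\end{equation}
whenever the radius on the right is positive. Hence, if $\psi$ is transcendental,
\begin{equation}\label{eq:comp}
M(r,H\circ\psi)\leq M(M(r,\psi),H)\leq M(3r,H\circ\psi),\quad\text{for large }r.
\end{equation}

\section{Proof of Theorem~\ref{thm:rigid}}\label{S:rigid}
The proof is long, so we first describe the idea. We find a point near which all the functions $u_j$ look like multiples of one exponential. Passing from one of them to another gives local symmetries of $h\circ u_j$, and the maximum principle forces these to commute to high accuracy. An estimate for Wronskians then turns this local information into algebraic relations.

Fix a free ultrafilter on $\N$. In this section all limits in $n$ are taken along it, and a statement about sequences is said to hold if the set of $n$ for which it is true lies in the ultrafilter. We usually omit the index $n$. We begin with the use of the maximum principle.

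\begin{lemma}\label{lem:parallel}
Suppose that $G_n,\beta_n,\gamma_n$ are non-constant and holomorphic on a fixed neighbourhood of $\zeta_*$, that $\beta_n,\gamma_n\to\id$, and that $G_n\circ\beta_n=G_n\circ\gamma_n=G_n$. Suppose that $(\gamma_n-\id)/\epsilon_n\to X$, where $\epsilon_n>0$ and $X(\zeta_*)\neq0$. Let $\zeta_n\to\zeta_*$ and set $\delta_n=\beta_n(\zeta_n)-\zeta_n$. If $\epsilon_n=O(|\delta_n|)$, then $\lim\delta_n/|\delta_n|$ is a real multiple of $X(\zeta_*)$.

In particular, if $(\beta_n-\id)/\epsilon_n'\to Y\not\equiv0$, where $\epsilon'_n>0$, then $Y/X$ is a real constant.
\end{lemma}
\begin{proof}
Take the circle about $\zeta_n$ of radius $A_n|\delta_n|$, where $A_n\to\infty$ so slowly that on this circle
\[
\beta_n^{\pm1}-\id=\pm\delta_n(1+o(1)),\qquad \gamma_n^{\pm1}-\id=\pm\epsilon_n(X(\zeta_*)+o(1)).
\]
None of these four maps can move a maximum point of $|G_n|$ on the circle into the open disc. So both displacements are asymptotically tangent to the circle at this point. For the last claim we can assume that $\epsilon_n\leq\epsilon_n'$. Then the meromorphic function $Y/X$ is real, and so constant.
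\end{proof}

The substitution $t=ne^\zeta$ gives the following special case.

\begin{lemma}\label{lem:infinity}
Suppose that $H$ is non-constant and holomorphic for large $|t|$, and is invariant under two germs $t+\beta t^{1-a}+\cdots$ and $t+\beta't^{1-a'}+\cdots$ at infinity, where $a,a'\in\N$ and $\beta\beta'\neq0$. Then $a=a'$ and $\beta'/\beta$ is real.
\end{lemma}

Now list the members of the $n$th system as $u_{0,n},u_{1,n},\ldots$, and consider the sequences $u_j=(u_{j,n})_n$. Sequences of complex numbers, modulo the ultrafilter, form an algebraically closed field. Let $\K$ be a countable algebraically closed subfield which contains the coefficients of a spanning set of the polynomial relations between the $u_j$, and set $\mathcal R=\K[u_0,u_1,\ldots]$. Then elements of $\mathcal R$ that are linearly independent over $\K$ have non-zero Wronskian. It is enough to find infinitely many $u_j$ that satisfy (A) or (B) with constants in $\K$, where $t$ is a $\K$-linear combination of them.

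We shall choose numbers $L=L_n\to\infty$. If $F$ is a sequence of holomorphic functions and $L^{-1}\log|F|$ is locally bounded above, then we denote its limit by $[F]$. We use the following standard facts; see \cite[Section~3.2]{Hormander}. Either $[F]\equiv-\infty$, or $[F]$ is subharmonic and the functions and their gradients converge in $L^1_{\rm loc}$. On a compact set, the limit of the maxima is at most the maximum of $[F]$. Also, the gradients of two subharmonic functions agree almost everywhere on the set where the functions agree. We write $\dist$ for hyperbolic distance in $\D$.

\begin{lemma}\label{lem:normalise}
After composing each system with a M\"obius map of $\D$ into itself, we can choose $L\to\infty$ so that the following hold.
\begin{enumerate}[(a)]
\item $[a]=0$ for $a\in\K\setminus\{0\}$.
\item There exists $P>0$ such that all members $u$ of the system satisfy $\log|u(z)|\leq Le^{P\dist(0,z)}$, and satisfy $\log|u|\leq Le^{-P/2}$ on a fixed open set. Some member $u_*$ satisfies $\log|u_*(0)|=L$.
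\item If $W$ is the Wronskian of $K$ linearly independent elements of $\mathcal R$ of degree at most $D$, where $D\geq1$, then on each compact set $[W]\leq CKD$ and $\int|[W]|\leq CKD$. Here $C$ depends only on the compact set.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal M(r)$ be the maximum of a subharmonic function on a hyperbolic disc of radius $r$ with given centre. The three circles theorem gives $\theta\in(0,1)$ such that $\mathcal M(2)\leq\theta\mathcal M(1)+(1-\theta)\mathcal M(3)$. Set $P=\log(2/\theta)$.

Replace each member $u(z)$ of a system by $u(\rho z)$, where $1/2<\rho<1$. Let $m(z)=\max_u\log^+|u(z)|$, and suppose that $m(z)e^{-P\dist(0,z)}$ attains its maximum $\Lambda$ at $w$. As $\rho\to1$ we have $\Lambda\to\infty$, and hence $|w|\to1$. Since $\mathcal R$ is countable, we can choose $\rho=\rho_n$ so that $\Lambda\to\infty$, $\dist(0,w)\geq2$, and each non-zero $a\in\K$ and each $W$ as in (c) satisfy
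\[
\log|a|=o(\Lambda),\qquad \max_{\dist(0,z)\leq1}\log|W(z)|\geq-\Lambda.
\]
Set $L=m(w)$. Compose with the automorphism of $\D$ that takes $0$ to $w$ and takes a point of the negative axis to $0$. Then (a) and (b) are immediate, as is the upper bound in (c).

For the rest of (c) we work in the coordinate before this automorphism. Choose points $w_0=0,w_1,\ldots,w_I=w$ with consecutive distances at most $1$, where $I=\lceil\dist(0,w)\rceil$. Write the maximum of $\log|W|$ on the hyperbolic disc of radius $1$ about $w_l$ as $-x_lKD\Lambda e^{Pl}$. By Cauchy's estimates, $\log|W|\leq2KD\Lambda e^{P(l+5)}$ on the disc of radius $3$ about $w_{l+1}$. The choice of $P$ now gives
\[
x_{l+1}\leq (x_l+2e^{5P})/2.
\]
As $x_0\leq1$, we obtain $x_I\leq2e^{5P}$. The automorphism changes $\log|W|$ by $O(K^2I)=o(L)$ on compact sets. So $[W]\geq-CKD$ at some point within distance $1$ of the origin. Together with the upper bound, this gives the bound on the integral.
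\end{proof}

The next lemma is the key estimate for Wronskians.

\begin{lemma}\label{lem:energy}
Let $V$ be a set of $K$ linearly independent monomials in the $u_j$, of degree at most $D$. There is a unitary transformation, depending on $n$, of $V$ into functions $F_1,\ldots,F_K$ with the following property. If $W_k$ is the Wronskian of $F_1,\ldots,F_k$, $W_0=1$ and $\lambda_k=[W_k]-[W_{k-1}]$, then
\[
\mathcal E_V=\frac1K\sum_{k=1}^K\left(\frac{|\lambda_k|}{D}+e^{\lambda_k/D}\,\frac{|\nabla\lambda_k|^2}{D^2}\right)
\]
has integral at most $C$ on each compact set, where $C$ does not depend on $V$.
\end{lemma}
\begin{proof}
Regard $V$ as a vector $F$, and set $\xi_k=F\wedge F'\wedge\dots\wedge F^{(k-1)}$. The coordinates of $\xi_k$ are the Wronskians $W_I$ of the subsets $I$ of size $k$. By Lemma~\ref{lem:normalise}(c), the limit of $L^{-1}\log|\xi_k|$ is not identically $-\infty$. The unitary group is transitive on decomposable unit $k$-vectors, so the mean of $\log(|\xi_k(z)|/|W_I(z)|)\geq0$ over this group is a finite constant. Hence we can choose the transformation so that all these functions have bounded integral over $\D$. Then $[W_I]=[W_k]$ whenever $|I|=k$.

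Now $W_{k-1}W_{k+1}$ is the Wronskian of $W_k$ and $W_{\{1,\ldots,k-1,k+1\}}$. Since $[F']\leq[F]$ for every $F$, we deduce that $\lambda_1\geq\lambda_2\geq\dots\geq\lambda_K$. Locally $\lambda_1\leq CD$, and $\sum\lambda_k=[W_K]$. So $\int\sum|\lambda_k|\leq CKD$.

Suppose first that the $[W_k]$ are smooth, and set $w_k=e^{\lambda_k/D}$ and $w_{K+1}=0$. Summation by parts gives
\[
\Delta\sum_kw_k=\frac1{D^2}\sum_kw_k|\nabla\lambda_k|^2+\frac1D\sum_k(w_k-w_{k+1})\Delta[W_k].
\]
The last sum is non-negative, and locally $\sum w_k\leq CK$. The result follows by integrating against a cut-off function. In general we mollify the $[W_k]$, which preserves all these inequalities, and apply Fatou's lemma.
\end{proof}

We pass to a subsequence of $(u_j)$, and renumber, so that the $u_j$ are either linearly independent or span a finite-dimensional space. By Lemma~\ref{lem:normalise}(c) and a diagonal argument we can also assume, for each $i$, that $[u_j-u_i]$ tends to a subharmonic function $\psi_i$ as $j\to\infty$, with almost everywhere convergence of values and gradients. We use the term \emph{test sequence} for each of the following sequences of sets $V$:
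\begin{itemize}
\item the sets $\{u_0,\ldots,u_{K-1}\}$, $K\in\N$, if the $u_j$ are linearly independent;
\item the sets $\{u_i^pu_j^q:p+q\leq D\}$, $D\in\N$, if $u_i,u_j$ are algebraically independent over $\K$.
\end{itemize}
Note that $K/D\to\infty$ along each test sequence. Let $\mathcal A$ be the smallest ring that contains $\mathcal R$ and is closed under $L^{-1}d/dz$. Let $\mathcal L$ be the countable set consisting of $u_*$, the $F\in\mathcal A$ with $[F]\not\equiv-\infty$, and all the $W_k$ from Lemma~\ref{lem:energy}.

We now choose the point at which to work. We say that a sequence $F$ of functions of $\zeta$ has \emph{exponent} $a$ if $F(\zeta)/F(0)\to e^{a\zeta}$ locally uniformly in $\C$.

\begin{lemma}\label{lem:point}
There exist $\kappa\neq0$ and points $z_n\to z_*\in\D$ such that the following hold in the variable $\zeta=\kappa L(z-z_n)$.
\begin{enumerate}[(a)]
\item Each $F\in\mathcal L$ has exponent $2\partial_z[F](z_*)/\kappa$, and $L^{-1}\log|F(0)|\to[F](z_*)>-\infty$.
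\item $[u_0](z_*)>0$, and $u_j(\zeta)/u_0(0)\to e^{\zeta+i\theta_j}$ for some $\theta_j\in[0,2\pi)$.
\item Fix $i$ and $b\neq1$. The supremum of $[u_j-u_i](z_*)$, over those $j$ for which $u_j-u_i$ has exponent $b$, is less than $[u_0](z_*)$.
\item $\liminf\mathcal E_V(z_*)<\infty$ along each test sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi_K=\max\{[u_*],[u_0],\ldots,[u_K]\}$. These functions increase almost everywhere to a subharmonic function $\varphi$, and their gradients converge almost everywhere along a subsequence. By Lemma~\ref{lem:normalise}(b), $\max\{\varphi,0\}$ is not constant. So $\varphi>0$ and $\nabla\varphi\neq0$ on a set of positive measure. We choose $z_*$ in this set with the following properties, each of which holds almost everywhere. All the $[F]$, $F\in\mathcal L$, and their gradients are finite and approximately continuous at $z_*$. The convergence statements above for $\varphi$ and the $\psi_i$ hold at $z_*$. If two of the functions $[F],\psi_i,\varphi_K,\varphi$ agree at $z_*$, then so do their gradients. Finally (d) holds; here we use Lemma~\ref{lem:energy} and Fatou's lemma. Set $\kappa=2\partial_z\varphi(z_*)$.

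Let $F\in\mathcal L$. On a disc compactly contained in $\D$, $F$ has $O(L)$ zeros $a$, and on a smaller disc $(F'/F)'=-\sum(z-a)^{-2}+O(L)$. The discs of radius $L^{-2/3}$ about these zeros have total area $o(1)$, and the integral of $\sum|z-a|^{-2}$ outside them is $O(L\log L)$. So, for $z$ outside a set of area $o(1)$, we have $(F'/F)'=O(L^{3/2})$ within distance $L^{-4/5}$ of $z$. Also $L^{-1}\log|F|\to[F]$ and $F'/(LF)\to2\partial_z[F]$ in measure. Approximate continuity and a diagonal argument now give points $z_n$ satisfying (a).

For infinitely many $K$, the maximum $\varphi_K(z_*)$ is attained by a function $u_l$ with non-zero exponent. On a fixed $\zeta$-disc, $u_l$ takes every value of modulus $|u_l(0)|$, including one at which $|h|$ is largest. At such a point $|u_j|\geq|u_l|$, because $h\circ u_j=h\circ u_l$. So $[u_j](z_*)=\varphi_K(z_*)$ for $j\leq K$. It follows that $[u_j](z_*)=\varphi(z_*)$ for all $j$, and hence that each $u_j$ has exponent $1$. The same comparison now gives $\lim|u_j(0)/u_l(0)|\geq1$ for all $j,l$, which proves (b).

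In (c), each $[u_j-u_i](z_*)$ is at most $\varphi(z_*)$, and equality is impossible because the gradients differ. If there are infinitely many such $j$, the same applies to their limit $\psi_i$.
\end{proof}

From now on all functions are functions of $\zeta$. Let $V$ be as in Lemma~\ref{lem:energy}. Its complex linear span is the kernel of
\[
(\partial-A_K)\cdots(\partial-A_1),\qquad A_k=(\log(W_k/W_{k-1}))',
\]
where $\partial=d/d\zeta$, and $A_k\to a_k=2\partial_z\lambda_k(z_*)/\kappa$. Let $\widehat V$ be the kernel of $\prod(\partial-a_k)$. Any sequence of non-zero elements of the span, divided by suitable constants, tends to a non-zero element of $\widehat V$. Conversely, each element of $\widehat V$ is a limit of linear combinations of $V$, and by Cramer's rule their coefficients are $e^{O(L)}$.

\begin{lemma}\label{lem:periodic}
There is no test sequence for which all functions in all the spaces $\widehat V$ have a common period $2\pi im$, $m\in\N$.
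\end{lemma}
\begin{proof}
Otherwise the $a_k$ are distinct elements of $m^{-1}\Z$. If $\mathcal E_V(z_*)\leq A$, then at least half of them satisfy $|a_k|\leq CD$, where $C$ depends only on $A$ and $\kappa$. So $K=O(D)$ along a subsequence, by Lemma~\ref{lem:point}(d). This is a contradiction.
\end{proof}

Set $G=h\circ u_j$. By a \emph{symmetry} we mean a sequence $\beta$ of holomorphic maps that tends, locally uniformly in $\C$, to a vertical translation, and satisfies $G\circ\beta=G$. The symmetries form a group. Write $u_j=u_0(0)e^{s_j}$, where $s_j\to\zeta+i\theta_j$. Then
\[
\gamma_{jl}=s_j^{-1}\circ s_l\quad\text{and}\quad T_j=s_j^{-1}\circ(s_j+2\pi i)
\]
are symmetries, with $u_j\circ\gamma_{jl}=u_l$ and $u_j\circ T_j=u_j$.

We say that a symmetry $\gamma\to\id$ is \emph{regular}, with \emph{field} $X$, if $(\gamma-\id)/\epsilon\to X\not\equiv0$ locally uniformly in $\C$, for some $\epsilon=\epsilon_n>0$. For example, if $j\neq l$ and $\theta_j=\theta_l$, then $\gamma_{jl}-\id\sim(u_l-u_j)/u_j$, and so $\gamma_{jl}$ is regular and its field is an exponential. By Lemma~\ref{lem:parallel}, any two fields have a real constant ratio. Moreover,
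\begin{equation}\label{eq:vertical}
\operatorname{Re}X\text{ has a zero on every vertical line}.
\end{equation}
Indeed, if $u_0(\zeta)$ is a maximum point of $|h|$ on the circle of radius $e^x|u_0(0)|$, then $|u_0(\gamma^{\pm1}(\zeta))|\geq|u_0(\zeta)|$. In the limit we obtain a zero of $\operatorname{Re}X$ with real part $x$.

\begin{lemma}\label{lem:commutator}
Suppose that $\gamma$ is regular, with field $X(0)e^{-a\zeta}$. Then $\gamma$ is not the commutator of two symmetries that tend to $\id$. If $a=0$, then it is not the commutator of any two symmetries.
\end{lemma}
\begin{proof}
Let $\Phi$ be a primitive of $1/(\gamma-\id)$. On compact sets $\Phi\circ\gamma=\Phi+1+O(\epsilon)$, and the error is $o(\epsilon)$ if $a=0$. Let $\beta$ be a symmetry, with $\beta\to\id$ unless $a=0$. Take a bounded sequence $\zeta_n$, and let $p$ be the integer nearest to $\operatorname{Re}(\Phi\circ\beta-\Phi)(\zeta_n)$. If $\beta\to\id$, then $p=o(1/\epsilon)$. If $a=0$, then $p=O(1/\epsilon)$ and $X$ is imaginary, by \eqref{eq:vertical}. In both cases $\beta^*=\gamma^{-p}\circ\beta\to\id$, and
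\[
\Phi\circ\beta^*=\Phi\circ\beta-p+o(1).
\]
The number $(\Phi\circ\beta^*-\Phi)(\zeta_n)$ has bounded real part. By Lemma~\ref{lem:parallel}, either it tends to $0$ or its argument tends to $0$ modulo $\pi$. So $\operatorname{Im}(\Phi\circ\beta-\Phi)\to0$ locally uniformly, and hence $\Phi\circ\beta-\Phi$ is a constant up to an error $o(1)$. Modulo $o(1)$, this constant is additive in $\beta$. It is therefore $0$ for a commutator, whereas it is $1$ for $\gamma$.
\end{proof}

We need one more piece of notation. Consider the sequences $F$ that are holomorphic, and bounded by $e^{O(L)}$, on discs which exhaust the $\zeta$-plane. The limit of $L^{-1}\log|F|$ is subharmonic and bounded above in $\C$, so it is a constant, which we denote by $\log\|F\|$. Thus $\max_{|\zeta|\leq r}|F|^{1/L}\to\|F\|$ for each $r>0$, and $\|\cdot\|$ is multiplicative and ultrametric. Let $\OO$ be the ring of these sequences, modulo those of norm zero. It is an integral domain, and it is complete, by a diagonal argument. Its constants form a complete field $\K'$, in which the non-zero elements of $\K$ have norm $1$. Differentiation does not increase the norm, and composition with a symmetry is an isometry.

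By Lemmas~\ref{lem:normalise}(c) and \ref{lem:point}, $\mathcal R$ embeds in $\OO$, and all the $u_j$ have the same norm, which exceeds $1$. So each field of Puiseux series $\K((u_i^{-1/m}))$ embeds in $\OO$. The exponent of a non-zero series is its degree in $u_i$. By Puiseux's theorem, if $u_j$ is algebraic over $\K(u_i)$, then it is such a series, of degree one.

We now complete the proof by considering two cases.

\medskip\noindent
\textbf{Case I.} \emph{Some regular symmetry has field $X(0)e^{-a\zeta}$ with $a\neq0$.}

By \eqref{eq:vertical}, $\operatorname{Re}a\neq0$. Conjugating by $\gamma_{0j}$ shows that $\theta_j\operatorname{Re}a\in\pi\Z$. So the indices fall into finitely many classes on which $\theta_j$ is constant. Fix an infinite class and an index $i$ in it. For the other $j$ in this class, $u_j-u_i$ has exponent $1-a$. By Lemma~\ref{lem:point}(c) there exists $q<1$ such that all the $\delta_j=\gamma_{ij}-\id$ satisfy $\|\delta_j\|\leq q$. In $\OO$ we have
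\[
C_jF:=F\circ\gamma_{ij}=\sum_{l\geq0}\frac{\delta_j^l}{l!}\,\partial^lF .
\]

We first show that the $C_j$ commute. Non-zero elements of $\OO$ that come from $\mathcal A$ have exponents, and so are invertible. Let $\mathcal B$ be the closure in $\OO$ of the field that they generate. It is invariant under $\kappa\partial$, and each of its non-zero elements has an exponent. Inverting the series $u_j=C_ju_i$ gives $\delta_j\in\kappa\mathcal B$. Hence $\gamma_{ij}\circ\gamma_{il}-\gamma_{il}\circ\gamma_{ij}\in\kappa\mathcal B$. If this were not zero in $\OO$, then the commutator would be regular, contrary to Lemma~\ref{lem:commutator}.

As $C_j-\id$ has operator norm at most $q$, the series for $\log C_j$ converges to a derivation. This is also a series in powers of $\partial$, so by applying it to the powers of $\zeta$ we see that it equals $\xi_j\partial$. Here $\|\xi_j-\delta_j\|<\|\delta_j\|$. These derivations commute, so the ratios $\xi_j/\xi_l$ are constant. Hence
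\begin{equation}\label{eq:flow}
u_j=\exp(b_j\mathcal D)u_i,\qquad\mathcal D=\xi\partial,
\end{equation}
where $\xi\to e^{-a\zeta}$, and the $b_j\in\K'$ are distinct and have norm at most $q$.

Suppose that all the $u_j$ are linearly independent. For large $K$, a fixed proportion of $u_0,\ldots,u_{K-1}$ belong to one infinite class. Substitute the series \eqref{eq:flow} into their Wronskian $W$. Terms in which a power of $\mathcal D$ is repeated vanish, so $\log\|W\|\leq CK-cK^2$. But $\log\|W\|=\sum\lambda_k(z_*)\geq-K\mathcal E_V(z_*)$, and this contradicts Lemma~\ref{lem:point}(d). So the $\K'$-span $\mathcal V$ of the $u_j$ is finite-dimensional, and hence closed.

The power series $b\mapsto\exp(b\mathcal D)u_i$, with values in $\OO/\mathcal V$, has bounded coefficients and vanishes at every $b_j$. Dividing by $p$ of the factors $b-b_j$ preserves the bound, and so its $l$th coefficient has norm $O(q^{p-l})$ for every $p$. Thus $\mathcal D^lu_i\in\mathcal V$ for all $l$.

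Let $Q$ be the monic polynomial of least degree with $Q(\mathcal D)u_i=0$. Each root $\lambda$ of $Q$ has an eigenfunction $F\in\mathcal V$. We can normalise $F$ to tend to a non-zero entire function, and then $\xi F'=\lambda F$ shows that $\lambda$ is a bounded sequence. Let $t$ be a primitive of $1/\xi$ with $t\to e^{a\zeta}/a$, so that $\mathcal D=d/dt$. Solving the differential equation, we obtain $u_i=u_i(0)k(t)$ in $\OO$, where $k$ is a sequence of entire functions with an entire limit $k_\infty$. Then $k_\infty(e^{a\zeta}/a)=e^\zeta$. It follows that $a=1/m$ for some $m\in\N$, and $k_\infty(t)=(at)^m$.

Now $t\circ T_i^m$ and $t$ have the same limit, and the same image under $k$. So they are equal in $\OO$. Hence each $u_j=u_i(0)k(t+b_j)$ in our class is invariant under $T_i^m$ in $\OO$. By Lemma~\ref{lem:periodic}, $u_j$ is algebraic over $\K(u_i)$. By the invariance, it lies in $\mathcal P=\K((u_i^{-1/m}))$.

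So $C_j$, and therefore $b_j\mathcal D$, preserves $\mathcal P$. The only constants in $\mathcal P$ are those in $\K$. After multiplying $\mathcal D$ by one non-zero $b_j$, we can therefore assume that all $b_j\in\K$, and that $\mathcal D$ preserves $\mathcal P$ and lowers degrees. The non-zero $\mathcal D^lu_i$ then have distinct exponents, and so are linearly independent over $\K'$. Hence there is a largest $p\geq1$ with $\mathcal D^pu_i\neq0$. Redefine $t$ to be $\mathcal D^{p-1}u_i/\mathcal D^pu_i\in\mathcal P$, so that $\mathcal Dt=1$. Then $u_i=k(t)$ for a polynomial $k$ over $\K$, and $u_j=k(t+b_j)$. Any $p+1$ of these translates span all polynomials in $t$ of degree at most $p$. This gives (A).

\medskip\noindent
\textbf{Case II.} \emph{Case I does not hold.}

We claim that every field $X$ is constant. If two of the $\theta_j$ are equal, then some field is an exponential, and hence so is $X$. Otherwise, conjugation shows that $X(\zeta+i\theta)/X(\zeta)$ is constant for a dense set of real $\theta$, and again $X$ is an exponential. This proves the claim. Fix any index $i$ and write $T=T_i$. By Lemma~\ref{lem:commutator}, for any symmetries $\beta_1,\beta_2$,
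\begin{equation}\label{eq:nolimit}
\begin{gathered}
\text{no sequence of constant multiples of }u_i\circ\beta_1\circ\beta_2-u_i\circ\beta_2\circ\beta_1\\
\text{tends to a non-zero entire function.}
\end{gathered}
\end{equation}
In particular this applies to $v=u_j\circ T-u_j$.

Suppose that $u_i,u_j$ are algebraically independent. By Lemma~\ref{lem:periodic}, there are polynomials $Q$ of bounded degree such that $F=Q(u_i,u_j)$ tends to a function that is not $2\pi i$-periodic. Taylor's formula gives
\[
F_0+F_1v+\dots+F_Dv^D=0,
\]
where $F_0=F-F\circ T$, and the other $F_l$ are polynomials of bounded degree in $u_i,u_j$. Each non-zero $F_l$, divided by a constant $c_l$, tends to a non-zero entire function. Take a connected compact set that avoids the zeros of these limits. At each of its points, two terms of the sum have comparable moduli. So $\log|v|$ is within $O(1)$ of one of the numbers $(l'-l)^{-1}\log|c_l/c_{l'}|$, and by connectedness it has bounded oscillation on the set. We apply this to arbitrarily large circles, joined to a fixed point $\zeta_0$. By the maximum principle, $v/v(\zeta_0)$ tends to a non-zero entire function. This contradicts \eqref{eq:nolimit}.

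So each $u_j$ is a Puiseux series in $u_i$. Since a non-zero series has an exponent, \eqref{eq:nolimit} shows first that $u_j\circ T=u_j$ in $\OO$. Thus $u_j=\sigma_j(u_i)$, where $\sigma_j(z)=\omega_jz+\cdots\in\K((1/z))$. It then shows that the formal series $\sigma_j$ commute. The $\omega_j$ are distinct, since otherwise some $\gamma_{jl}$ would have a non-constant field.

The $\sigma_j$ can be linearised simultaneously. Indeed, if they all have the form $\omega_jz+c_jz^{1-p}+\cdots$, then
\[
c_l(\omega_j-\omega_j^{1-p})=c_j(\omega_l-\omega_l^{1-p}).
\]
Choose $j$ with $\omega_j^p\neq1$, and remove $c_j$ by a conjugacy $z+cz^{1-p}$. Then all the $c_l$ vanish, and we continue with $p+1$. We obtain $u_j=k(\omega_jt)$, where $k(t)=t+k_0+k_1t^{-1}+\cdots$.

By Lemma~\ref{lem:periodic} the $u_j$ are not linearly independent, so they span a finite-dimensional space. The sequences $(\omega_j^p)_j$, $p\in\Z$, are linearly independent. So $k$ has only finitely many terms, and $t$ is a linear combination of the $u_j$. This gives (B), and completes the proof of Theorem~\ref{thm:rigid}.

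\section{Proof of Theorem~\ref{thm:division}}\label{S:division}
Theorem~\ref{thm:rigid} also applies to finite sets of distinct non-constant \emph{entire} functions $u_j$ such that $h\circ u_j$ is independent of $j$. Indeed, by interpolation there is a holomorphic map $\psi:\D\to\C$ such that $u_0\circ\psi$ has infinite order, and the resulting identities pass back to the $u_j$. We call these sets fibre systems too.

\begin{lemma}\label{lem:consequences}
\begin{enumerate}[(a)]
\item The dimension of the span of a fibre system is bounded by an absolute constant.
\item Suppose in Theorem~\ref{thm:rigid} that each $h$ has period $2\pi i$. Then, for each $K$, one of the systems contains $K$ functions that differ by constants.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply the theorem to bases chosen from the systems; standard functions span at most $D+2$ dimensions. For (b), note that $h\circ k$ is invariant under the germ $k^{-1}(k(t)+2\pi i)=t+\beta t^{1-a}+\cdots$, where $a$ is the degree of $k$ at infinity. In case (B), conjugation and Lemma~\ref{lem:infinity} show that the roots of unity $\omega_j/\omega_l$ are real, which is impossible if $K\geq3$. In case (A), $h\circ k$ is periodic, and so $a=1$ by the same lemma.
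\end{proof}

Next we compare the growth of commuting maps. Note that their lifts commute up to an additive constant.

\begin{lemma}\label{lem:growth}
Suppose that $f,d$ are transcendental entire functions and that $d\circ f-f\circ d$ is constant. Then there exists $p\in\Z$ such that $M^{p-4}(r,f)\leq M(r,d)\leq M^{p+1}(r,f)$ for large $r$.
\end{lemma}
\begin{proof}
Write $\mu=M(\cdot,f)$ and $\nu=M(\cdot,d)$. By \eqref{eq:comp}, for large $r$,
\[
\nu(\mu(r))\leq\mu(\nu(4r)),\qquad\mu(\nu(r))\leq\nu(\mu(4r)),\qquad\mu(2r)\geq8\mu(r).
\]
So the inequality $\nu(8r)\leq\mu^p(r)$ passes from $r$ to $\mu(r)$, and the inequality $\nu(r)\geq\mu^{p-2}(8r)$ passes from $r$ to $\mu(4r)$. Fix a large $r_0$, and take the least $p$ for which the first holds at $r_0$. Then the second holds at $8r_0$. The result follows by monotonicity.
\end{proof}

We say that $g$ is \emph{fast} if there exists $N_0$ such that $M^{N_0}(r,\tilde g)\geq e^r$ for large $r$. This is always so when $S=\Cs$, because then $\tilde g'$ is periodic and non-constant. For fast maps the next lemma produces fibre systems. Its proof is a quantitative form of the proof of the Gross star theorem, which says that an inverse branch of an entire function can be continued along almost every ray.

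\begin{lemma}\label{lem:fast}
Suppose that $g$ is a fast transcendental entire function and $m\in\N$, and set $b=g^m$. Then there exists $N$ with the following property. Suppose that $d$ is entire, that $d\circ b-b\circ d$ is constant, and that $M(r,d)\geq M^N(r,g)$ for large $r$. Let $x_0,\ldots,x_m$ be germs at $w_0$ such that each $b(x_j(w))-w$ is constant, with $b(x_0(w))=w$. If the Riemann surface of the germ $(x_0,\ldots,x_m)$ has universal cover $\D$, then $d\circ x_0$ has infinite order there.
\end{lemma}
\begin{proof}
Suppose that the germs are defined, and bounded by $r_0$, for $|w-w_0|\leq2\epsilon$. Let $R$ be large. By the maximum principle, there is a continuum which crosses the annulus $\{R\leq|w|\leq2R\}$, lies in it, and on which $|d|\geq M(R,d)$. Choose $w'$ with $|w'-w_0|\leq\epsilon$, at distance at least $\epsilon/2$ from the line through two points of the continuum that are at least $R$ apart. The segments of length $3R$ from $w'$ then meet the continuum for a set of directions of measure at least $c/R$.

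Set $r_1=\exp(R^6)$. Continue $x_j$ as far as possible along each segment. This gives a univalent function on a star-shaped domain. Let $\Theta$ be the measure of the set of directions in which $|x_j|$ reaches $r_1$. For $r_0<r<r_1$, the curves $\{|x_j|=r\}$ have total length at least $\epsilon\Theta$. By the Cauchy--Schwarz inequality,
\[
(\epsilon\Theta)^2\log(r_1/r_0)\leq2\pi\cdot9\pi R^2,
\]
and so $\Theta=O(R^{-2})$.

Set $A=M(10r_1,b)$. By Cartan's minimum modulus estimate \cite[Chapter~I, Theorem~11]{Levin}, $|b'(x)|\geq e^{-A}$ for $|x|\leq r_1$, outside discs whose radii have sum at most $A^{-2}$. The images of these discs under $b$ have total diameter $O(1/A)$. So we can choose a segment that meets the continuum and along which, for $|w-w'|\geq\epsilon$, every $x_j$ satisfies $|x_j|<r_1$ and $|b'(x_j)|\geq e^{-A}$. At each such point the $x_j$ extend to a disc of radius $e^{-3A}$. In particular they continue along the whole segment.

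We have reached a point at hyperbolic distance at most $e^{4A}$ from the base point, at which
\[
|b(d(x_0))|\geq M(R,d)-O(1),\quad\text{and so}\quad|d(x_0)|\geq M^{N-m-1}(R,g).
\]
Since $g$ is fast, the last quantity exceeds $\exp\exp(e^{5A})$ for large $R$, provided that $N$ is large enough in terms of $g$ and $m$. The result follows.
\end{proof}

For the other maps we use Ritt's theory of polynomials, in the following form \cite[Theorems~5 and~8]{Schinzel}. If $A\circ B=C\circ D$, then we can cancel a common left factor of $A,C$ and a common right factor of $B,D$ to obtain $A_1\circ B_1=C_1\circ D_1$, where $n=\deg B_1=\deg C_1$ and $n'=\deg A_1=\deg D_1$ are coprime. If $n\leq n'$, then $C_1$ is \emph{elementary}; that is, up to affine maps on both sides, it is $z^n$ or a Chebyshev polynomial. Since the degrees are coprime, $D$ maps a generic fibre of $B$ onto a fibre of $C_1$.

\begin{lemma}\label{lem:slow}
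Suppose that $b,d$ are commuting transcendental entire functions, and that the minimum modulus of $b\circ d$ is unbounded. Then, possibly after interchanging $b$ and $d$, there is an elementary polynomial $P$ such that $b$ is constant on the fibres of $P$, and $P\circ d$ is constant on the fibres of $b$.
\end{lemma}
\begin{proof}
Let $\rho$ be large and not the modulus of a critical value of $b\circ d$. The component $\Omega$ of $\{|b\circ d|<\rho\}$ that contains $0$ is a bounded Jordan domain. We have a commutative square of proper maps between $\Omega$, $b(\Omega)$, $d(\Omega)$ and $\{|w|<\rho\}$. Attach to each domain the cyclic cover of $\{|w|\geq\rho\}$ that matches its boundary. This gives four copies of $\C$, and a square of polynomials.

After interchanging $b$ and $d$ if necessary, we therefore have the following for a sequence $\rho\to\infty$. There are an elementary polynomial $P_\rho$ and a univalent map $\psi_\rho$ on $d(\Omega)$, such that $d$ maps the generic fibres of $b|_\Omega$ onto those of $\pi_\rho=P_\rho\circ\psi_\rho$. In particular $b$, and each later $\pi_{\rho'}$, is a holomorphic function of $\pi_\rho$ on $d(\Omega)$. The domains $d(\Omega)$ exhaust $\C$, so the $\psi_\rho$, once normalised, tend to an affine map. It is enough to show that they can be normalised so that $P_\rho$ is eventually constant.

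If each $\pi_\rho$ has at most one critical point, then this point does not depend on $\rho$, and $\deg P_\rho$ is at most the local degree of $b$ there. We take $P_\rho=z^n$. Otherwise, $P_\rho$ is eventually a Chebyshev polynomial of degree at least $3$. Then $\psi_\rho^{-1}(\pm1)$ are the only non-critical points of $\pi_\rho$ that share a fibre with a critical point. They keep this property for $\pi_{\rho'}$, whose local degrees are at most $2$. So they do not depend on $\rho$. As the critical points of $b$ do not accumulate, $\deg P_\rho$ is again bounded.
\end{proof}

We now prove Theorem~\ref{thm:division}. It is enough to show that $d$ is constant on the fibres of $g$. For then $d=d_1\circ g$, with $d_1$ holomorphic on $g(S)$, and $g\circ d_1=d$. If $g$ omits a point of $S$, then $S=\C$, and this identity shows that the singularity of $d_1$ there is removable.

Suppose, by way of contradiction, that for each $m$ there is a map $d$ as in the theorem, with $N$ as large as we wish, that is not constant on the fibres of $g$. The set of values on whose fibre $d$ is not constant is open, and it is dense by the Gross star theorem. Choose $x_0$ so that $g(x_0),\ldots,g^m(x_0)$ lie in this set, and so that $g^m(x_0)$ is not on the orbit of a critical or omitted value. For $1\leq j\leq m$ we can then choose $x_j$ such that $g^j(x_j)=g^j(x_0)$ and $d(g^{j-1}(x_j))\neq d(g^{j-1}(x_0))$. Extend the $x_j$ to inverse branches of $g^m$. Since $d$ commutes with $g$, for $i<j$ we have
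\begin{equation}\label{eq:tree}
g^l\circ d\circ x_i=g^l\circ d\circ x_j\quad\text{if and only if}\quad l\geq j.
\end{equation}
We first prove the following.

\medskip\noindent
\emph{Claim. There exists $D$ such that, for arbitrarily large $n$, there are $m\in\N$ and $k(t)=t+k_0+\dots+k_Dt^{-D}$ for which $g^m\circ k$ is invariant under $t\mapsto e^{2\pi i/n}t$. If $S=\Cs$, then we can take $k(t)=t$.}
\medskip

Suppose that $g$ is not fast. Then $S=\C$, and no $M^p(r,g)$ is eventually greater than a function $\exp(r^\epsilon)$. By Lemma~\ref{lem:growth}, $g^m\circ d$ has lower order zero. So its minimum modulus is unbounded, by Kjellberg's $\cos\pi\rho$ theorem \cite{Kjellberg}. Apply Lemma~\ref{lem:slow} with $b=g^m$. No interchange can occur, since $P\circ g^m$ grows too slowly to be an entire function of $d$. The $m+1$ distinct functions $d\circ x_j$ have the same image under $P$, so $n=\deg P>m$. There is a map $k(t)=t+k_0+k_1/t$ for which $P\circ k$ is a function of $t^n$, as required.

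Suppose now that $g$ is fast. By Lemma~\ref{lem:fast}, applied to the lifts, we obtain a fibre system $u_0,\ldots,u_m$, on $\D$ or on $\C$, with $E\circ u_j=d\circ x_j$ and $h=g^m\circ E$. If $S=\Cs$, then Lemma~\ref{lem:consequences}(b) shows that some $g^m$ is invariant under $K$ distinct maps $t\mapsto\omega t$. Such maps form a finite cyclic group, so the claim holds. If $S=\C$, then we apply Theorem~\ref{thm:rigid}. The claim follows in the same way if (B) occurs for arbitrarily large $K$.

Otherwise, for each large $K$, we have $u_{j_l}=k(t+b_l)$ for some $j_1<\dots<j_K$. By \eqref{eq:tree}, $H=g^{j_2}\circ k$ has period $b_2-b_1$. The entire functions $H(z+b_l)$, $2\leq l\leq K$, are distinct and form a fibre system with $h=g^m$. They also have the same mean value over the segment $[0,b_2-b_1]$. Apply Theorem~\ref{thm:rigid} to these systems. If $\hat k$ is a polynomial, then the mean value of $\hat k(\hat t(z)+b)$ is a polynomial in $b$ of the same degree. So (A) cannot occur for large $K$. Hence (B) occurs, and the claim is proved.

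Next we show that $k$ is the same for all $n>2D+2$. Suppose that $k$ and $\hat k$ correspond to the rotations $\omega$ and $\hat\omega$, and that
\[
\chi=k^{-1}\circ\hat k=t+\beta t^{1-a}+\cdots,\qquad\beta\neq0,\quad1\leq a\leq D+1.
\]
For large $m$, $g^m\circ k$ is invariant under $\omega t$ and under $\chi(\hat\omega\chi^{-1}(t))$. So it is invariant under their commutator
\[
t+\beta(\hat\omega^{-a}-1)(\omega^{-a}-1)t^{1-a}+\cdots.
\]
Conjugation by $\omega$ multiplies this non-zero coefficient by $\omega^{-a}$, which is not real. This contradicts Lemma~\ref{lem:infinity}.

Finally, set $H(z)=g(k(e^z))$ if $S=\C$, and $H=\tilde g^2$ if $S=\Cs$. Then $H'$ has period $2\pi i$. It is not of exponential type, so it has infinitely many non-zero Fourier coefficients. For $n$ as in the claim, the distinct functions among $H(z+2\pi ij/n)$, $0\leq j<n$, form a fibre system. By Lemma~\ref{lem:consequences}(a), the frequencies of $H'$ lie in a bounded number of residue classes modulo $n$. This is false for large $n$, and the proof is complete.

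\section{Proof of Theorem~\ref{thm:flow}}\label{S:flow}
We can assume that $0<\alpha<1$. We replace each $\phi_s$ by a lift, with $\phi_0=\id$. Then $\phi_s\circ\phi_t-\phi_{s+t}$ is a constant in $\Lambda$, where $\Lambda=\{0\}$ if $S=\C$, and $\Lambda=2\pi i\Z$ if $S=\Cs$. Conjugating by a translation, we can assume that $a_s=\phi_s'(0)\neq0$ for all $s\in\Gamma$. We set
\[
e_s=(\phi_s-\phi_s(0))/a_s,\qquad\ell(m+n\alpha)=|m|+|n|.
\]

\begin{lemma}\label{lem:cocycle}
The functions $e_s$, $s\in\Gamma\cap[0,5]$, are locally uniformly bounded in $\C$. There exists $C_0$ such that, for $s,s'\in\Gamma\cap[0,5]$ and $q=\ell(s'-s)$,
\[
e^{-C_0q}\leq|a_{s'}/a_s|\leq e^{C_0q},\qquad\min_{\lambda\in\Lambda}|\phi_{s'}(0)-\phi_s(0)+\lambda|\leq|a_s|e^{C_0q}.
\]
\end{lemma}
\begin{proof}
The function $\phi_5$ is constant on the fibres of each $e_s$. So the $e_s$ are univalent on a fixed disc about $0$. Fix $z_1\neq0$ in this disc. By Koebe's theorem, the $e_s$ are bounded near $0$, and $|e_s(z_1)|$ is bounded above and below. The functions $e_s/e_s(z_1)$ omit $0$ and $1$ outside the discrete set $\phi_5^{-1}(\phi_5(\{0,z_1\}))$. The first claim follows from Montel's theorem and the maximum principle.

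Let $t\in\{1,\alpha\}$. Since $\phi_5'(\phi_t(0))\neq0$, Hurwitz's theorem shows that $|e_s'(\phi_t(0))|$ is bounded below. Also
\[
a_{s+t}=a_sa_te_s'(\phi_t(0)),\qquad\phi_{s+t}(0)-\phi_s(0)\in a_se_s(\phi_t(0))+\Lambda.
\]
This gives the estimates when $q=1$. In general, we can pass from $s$ to $s'$ by $q$ steps $\pm1,\pm\alpha$ without leaving $[0,5]$. Indeed, while steps of both signs remain, we step down if the current value is at least $1$, and up otherwise.
\end{proof}

Suppose that some $\phi_s$ is not affine. Then neither is $\phi_1$, so there exist $x\neq y$ with $\phi_1(x)=\phi_1(y)$. The idea is to look at the flow just before $x$ and $y$ meet. There even a very short time roughly squares the size of large discs, and these short times have a finite sum.

Set $Q_j=(3/2)^j$, for $j\geq0$. By Dirichlet's theorem there exist $\epsilon_j\in\Gamma$ with $0<\epsilon_j\leq1/Q_j$ and $\ell(\epsilon_j)\leq3Q_j$. Fix $J\in\N$; no constant below depends on $J$. The set of $s\in\Gamma$ with $\phi_s(x)=\phi_s(y)$ is closed upwards, and it contains $1$ but not $0$. So we can choose $s\in\Gamma\cap[0,1]$ such that
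\[
\phi_s(x)\neq\phi_s(y),\qquad\phi_{s+\epsilon_j}(x)=\phi_{s+\epsilon_j}(y),\quad\text{for }0\leq j<J.
\]
Let $A(z)=\phi_s(0)+a_sz$, and set $\psi_j=A^{-1}\circ(\phi_{\epsilon_j}+\lambda_j)\circ A$, where $\lambda_j\in\Lambda$. Then
\[
\psi_j\circ e_s=\psi_j(0)+(a_{s+\epsilon_j}/a_s)\,e_{s+\epsilon_j}.
\]
By Lemma~\ref{lem:cocycle} we can choose $\lambda_j$ so that $|\psi_j(0)|\leq e^{CQ_j}$, and we have $|\psi_j'(0)|\geq e^{-CQ_j}$. The points $x'=e_s(x)$ and $y'=e_s(y)$ are distinct, lie in a fixed disc, and have the same image $w_j$ under $\psi_j$, with $|w_j|\leq e^{CQ_j}$. So
\[
\psi_j(z)=w_j+(z-x')(z-y')\chi_j(z),
\]
with $\chi_j$ entire. The bound on $\psi_j'(0)$ gives $M(1,\chi_j)\geq e^{-CQ_j}$. Hence, for $r\geq C$,
\[
M(r,\psi_j)\geq e^{-CQ_j}r^2-e^{CQ_j}.
\]

Set $r_j=\exp(C_1Q_j)$, so that $r_{j+1}=r_j^{3/2}$. If $C_1>6C_0$ is large enough, then \eqref{eq:bohr} gives $M(r_j,H\circ\psi_j)\geq M(r_{j+1},H)$ for every entire function $H$. It follows that $\Psi=\psi_{J-1}\circ\dots\circ\psi_0$ satisfies
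\[
M(r_0,\Psi-\Psi(0))\geq r_J.
\]

On the other hand, $\sigma=\epsilon_0+\dots+\epsilon_{J-1}$ satisfies $\sigma\leq3$ and $\ell(\sigma)\leq6Q_J$, and
\[
(\Psi-\Psi(0))\circ e_s=(a_{s+\sigma}/a_s)\,e_{s+\sigma}.
\]
Since $M(r,e_s)\geq r$, we deduce from \eqref{eq:bohr} and Lemma~\ref{lem:cocycle} that
\[
\exp(C_1Q_J)=r_J\leq e^{6C_0Q_J}M(2r_0/c_0,e_{s+\sigma})\leq C_2e^{6C_0Q_J}.
\]
This is false for large $J$, which completes the proof.

\section{Proofs of Theorems~\ref{thm:entire} and~\ref{thm:cstar}}\label{S:main}
Let $f,g$ be commuting transcendental self-maps of $S$. We first measure growth in units of $f$. If $d$ commutes with $f$ and has a transcendental lift, then Lemma~\ref{lem:growth}, applied to the lifts, gives an integer $p(d)$. By \eqref{eq:comp}, $p(d\circ d')-p(d)-p(d')$ is bounded by an absolute constant. So
\[
\tau(d)=\lim_{n\to\infty}p(d^n)/n
\]
exists, differs from $p(d)$ by a bounded amount, and is additive on commuting maps. We have $\tau(f)=1$. Also $\alpha=\tau(g)>0$, by Lemma~\ref{lem:growth} with the roles of $f$ and $g$ reversed.

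For $\gamma=(a,b)\in\Z^2$ set $\tau(\gamma)=a+b\alpha$, and set $F_\gamma=f^a\circ g^b$ if $a,b\geq0$. Every non-constant self-map of $S$ has dense image, and so can be cancelled on the right.

\begin{lemma}\label{lem:halfplane}
There exists $\tau_0$ such that $F_\gamma$ can be defined, as a holomorphic self-map of $S$, for all $\gamma\in\Z^2$ with $\tau(\gamma)\geq\tau_0$, in such a way that $F_{\gamma+\gamma'}=F_\gamma\circ F_{\gamma'}$.
\end{lemma}
\begin{proof}
Choose $\tau_0$ so large that any $d$ with $\tau(d)\geq\tau_0$ satisfies the growth condition of Theorem~\ref{thm:division} for both $f$ and $g$. Start from some $F_{\gamma+\eta}$ with $\eta,\gamma+\eta\in\N^2$, and divide repeatedly by $f$ and $g$. By cancellation, each quotient commutes with $f$ and $g$. If $\tau_0$ is large, then its lift is transcendental, and by additivity it has the expected value of $\tau$, which is at least $\tau_0$. So the process can be continued until we reach $\gamma$. Independence of the choices, and the composition law, follow by cancellation.
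\end{proof}

We now pass to a quotient on which $\tau_0$ can be replaced by $0$. We use the greatest common right factor constructed by Eremenko and Rubel \cite{ER} from a theorem of Grauert; see also \cite{Ng}. For any family of non-constant entire functions $F$, there is an entire function $\pi$ such that $\pi(x)=\pi(y)$ exactly when $(x,y)$ is a non-isolated point of the set
\[
\{(x,y):F(x)=F(y)\text{ for every }F\text{ in the family}\}.
\]
We apply this to the functions $F_\gamma\circ E$ with $\tau(\gamma)\geq\tau_0$. The result is a function of $E$, so we can regard $\pi$ as a function on $S$. Each of these $F_\gamma$ is a holomorphic function of $\pi$.

The range of $\pi\circ F_\eta$ decreases as $\eta\in\N^2$ increases. By Picard's theorem it is eventually a fixed set $X$, which we can identify with $\C$ or $\Cs$.

Suppose that $\delta\in\Z^2$, that $\tau(\delta)\geq0$, and that both coordinates of $\eta$ are large. If $\pi\circ F_\eta$ takes equal values at $x$ and $y$, then so does
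\[
F_\gamma\circ F_{\eta+\delta}=F_{\gamma+\delta}\circ F_\eta,\quad\text{whenever }\tau(\gamma)\geq\tau_0.
\]
No such pair $(x,y)$ is isolated, and so $\pi\circ F_{\eta+\delta}$ also takes equal values at $x$ and $y$. Hence there is a holomorphic map $\phi_\delta:X\to X$ such that
\[
\phi_\delta\circ\pi\circ F_\eta=\pi\circ F_{\eta+\delta}.
\]
By cancellation, $\phi_\delta$ does not depend on $\eta$, and $\phi_{\delta+\delta'}=\phi_\delta\circ\phi_{\delta'}$.

Fix a large $\eta$ and set $q=\pi\circ F_\eta:S\to X$. For large $m$, the map $F_{(m,0)-\eta}$ is a function of $\pi$. So there is a holomorphic map $p:X\to S$ such that
\[
f^m=p\circ q,\qquad q\circ p=\phi_{(m,0)}.
\]
Since $\phi_{(2m,0)}=q\circ f^m\circ p$, the map $q\circ p$ is not rational, and so it has no affine lift. It follows from Theorem~\ref{thm:flow} that $\alpha$ is rational.

Choose a large $m$ with $m=n\alpha$ for some $n\in\N$. Then $T=\phi_{(-m,n)}$ is an automorphism of $X$, with inverse $\phi_{(m,-n)}$, and it commutes with $q\circ p$. Moreover
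\[
g^n\circ f^m=p\circ q\circ g^n=p\circ T\circ q\circ f^m,
\]
and so $g^n=p\circ T\circ q$. If $T$ has finite order, then we can replace $(m,n)$ by a multiple for which $T=\id$. This gives $f^m=g^n$.

Suppose that $T$ has infinite order. A holomorphic function on $\Cs$ that commutes with $z\mapsto\lambda z$, where $\lambda$ is not a root of unity, is linear. Since $q\circ p$ is not rational, it follows that $X=\C$ and that $T$ is a translation. After rescaling $X$, we have $T(z)=z+1$. This proves Theorem~\ref{thm:entire}.

It remains to exclude this last case when $S=\Cs$. Write $p=\exp\circ\,u$, with $u$ entire. Then
\[
q(e^{u(z+j)})=q(e^{u(z)})+j,\quad\text{for }j\in\N.
\]
So the functions $u(z+j)$ are distinct, and they have the same composition with the $2\pi i$-periodic entire function $h(z)=\exp(2\pi i\,q(e^z))$. By Lemma~\ref{lem:consequences}(b), two of them differ by a constant. Hence there exist $\lambda\in\Cs$ and $j\in\N$ such that $q(\lambda w)=q(w)+j$ for $w\in\Cs$. This is impossible, because $q(\lambda w)$ and $q(w)$ have the same constant term in their Laurent series. This completes the proof of Theorem~\ref{thm:cstar}.

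\end{document}
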